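\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title{How close is too close at a neckpinch?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider two closed embedded mean curvature flows in $\R^{n+1}$, smooth for $t<T$, whose Hausdorff distance decays faster than every power of $T-t$. Daniels-Holgate and Hershkovits proved that the flows coincide if they end in a compact singularity. We reach the same conclusion in the presence of arbitrary neck singularities, including those of Type II, of Type I cylindrical singularities of every rank, and of asymptotically conical ones. In particular, no hypothesis on the singularities is needed for spheres or mean convex surfaces in $\R^3$, or for two-convex hypersurfaces. On the way, we show that a Type II neck singularity is isolated and has curvature of order $(T-t)^{1/m-1}$ for an integer $m\ge3$.
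\end{abstract}
\maketitle

\section{Introduction}

By Huisken's monotonicity formula, singularities of mean curvature flow (MCF) are modelled on self-shrinkers. Once the model is known, one would like to tell apart the flows which share it. \emph{Can two different flows agree to infinite order at a singular time?}

When one flow is a shrinking sphere, the possible rates of approach were studied by Sesum \cite{Ses} and Strehlke \cite{Str}. Martin-Hagemayer and Sesum \cite{MS} excluded super-polynomial convergence to any compact shrinker. Daniels-Holgate and Hershkovits \cite{DH1} then showed that two flows with a multiplicity one compact singularity coincide if they are super-polynomially close. In \cite{DH2} they proved backwards uniqueness for flows whose singularities are all asymptotically conical, leaving the cylindrical case to future work. For cylinders, Huang and Zhao \cite{HZ} excluded super-polynomial convergence to the cylinder itself, for flows which are global graphs over it with small gradient. Song \cite{So} has a counterpart for conical shrinkers. None of these results applies to a closed flow with a neckpinch.

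Call a singular point $(x_0,T)$ \emph{compact}, \emph{conical} or \emph{cylindrical} if a tangent flow there has multiplicity one and is given, respectively, by a smooth compact shrinker, a smooth asymptotically conical shrinker, or $S^k\times\R^{n-k}$ with $1\le k\le n-1$. When $k=n-1$ we speak of a \emph{neck}. The point is of \emph{Type I} if $|A|^2\le C/(T-t)$ in a fixed ball about $x_0$, and of \emph{Type II} otherwise.

\begin{theorem}\label{main}
Let $(M^i_t)_{t\in[0,T)}$, $i=1,2$, be smooth closed embedded mean curvature flows in $\R^{n+1}$, $n\ge2$. Suppose that each singular point of either flow at time $T$ is compact, conical, a neck, or cylindrical of Type I. If
\begin{equation}\label{close}
\lim_{t\to T}\frac{d_H(M^1_t,M^2_t)}{(T-t)^N}=0\qquad\text{for every }N\in\mathbb N,
\end{equation}
then $M^1_t=M^2_t$ for all $t\in[0,T)$.
\end{theorem}

The singularities need not be isolated, and different kinds may occur together.

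\begin{corollary}\label{cor}
Condition \eqref{close} forces $M^1_t=M^2_t$ if each of the two closed embedded flows is one of the following: a flow of spheres in $\R^3$; a mean convex flow in $\R^3$; a two-convex flow in $\R^{n+1}$; a mean convex Type I flow in $\R^{n+1}$.
\end{corollary}

Indeed, all tangent flows in these cases are multiplicity one spheres or cylinders, and in the first three cases the cylinders are necks \cite{BK,Br,Wh}.

For Type II necks we need to know that the behaviour in the examples of Angenent and Vel\'azquez \cite{AV} is the only possible one, without any symmetry. A full description is given in Theorem \ref{structure}. It implies the following.

\begin{theorem}\label{rate}
Let $(x_0,T)$ be a Type II neck singularity of a smooth closed embedded flow $(M_t)_{t<T}$. Then $x_0$ is isolated among the singular points at time $T$. Moreover, there is an integer $m\ge3$ such that, for small $r$ and as $t\to T$, $\sup_{M_t\cap B_r(x_0)}|A|$ is comparable to $(T-t)^{1/m-1}$.
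\end{theorem}

As in \cite{DH1}, we write one flow as a graph $u$ over the other and bound a frequency of $u$. There, the whole rescaled flow is static up to time-integrable errors. This fails at a noncompact singularity, and we use one-sided estimates instead. Near a Type I cylindrical point we show that $2(T-t)HA\le 1+C|\log(T-t)|^{-3/2}$, so no Gaussian weight is needed at all. At a conical point we use a Gaussian only in the core, as in \cite{DH2}, and control the resulting error by gaps in a Dirichlet spectrum. At a Type II neck we use weights whose gradient flow outruns the tip; an explicit inequality on the bowl soliton then gives the right sign. The order $m$ is found by extending the flow holomorphically along the axis of the neck.

Several tools are borrowed. The frequency identity belongs to the tradition of \cite{AN,Po}, and we use it in the form of \cite{EKPV}. The mode analysis at cylinders follows \cite{FK,SX}, with a variant of the non-concentration estimate of \cite{SWX1}. The holomorphic extension uses Angenent's parameter trick \cite{An}, and the weight for odd $m$ is inspired by \cite{ESS}.

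\begin{remark}
We do not prove Theorem \ref{main} for arbitrary singularities. In $\R^3$, by \cite{BK,Wa}, the only case left is a shrinker which has a cylindrical end but is not a cylinder. Ilmanen conjectured that there is no such shrinker. In higher dimensions the remaining cases include Type II singularities modelled on $S^k\times\R^{n-k}$ with $k\le n-2$.
\end{remark}

Section \ref{s2} contains the frequency identity, and Section \ref{s3} treats Type I singularities. Section \ref{s4} describes Type II necks, and Section \ref{s5} constructs weights for them. Theorem \ref{main} is proved in Section \ref{s6}. The Appendix derives the equations used in Section \ref{s4}.

Throughout, $s=T-t$ and $\tau=-\log s$. ``Late'' means close to $T$, and $O(s^\infty)$ means $O(s^N)$ for every $N$. The normal $\nu$ points outwards, spheres have $H>0$, and on $M_t$ the derivative $\partial_t$ follows the normal motion. Positive constants $c,C$, including exponents, may change from line to line. We freely use pseudolocality \cite{INS} and the interior estimates for MCF.

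\section{Linearized MCF with weights and errors}\label{s2}

Let $u$ be a smooth function on a closed flow $M_t$, and let $f$ be smooth near its support. With norms taken in $L^2(M_t)$, set
\begin{gather*}
v=e^{f/2}u,\qquad E=e^{f/2}(\partial_t-\Delta-|A|^2)u,\qquad \cD=\partial_t+\nabla f\cdot\nabla,\\
W=\tfrac12\partial_tf+\tfrac14|\nabla f|^2+|A|^2-\tfrac12H^2,\qquad P=\tfrac12\Delta(\Delta f-H^2)-\cD W,\\
S=-\Delta-W,\qquad \lambda=\langle Sv,v\rangle/\|v\|^2 .
\end{gather*}

\begin{proposition}\label{freq}
While $v\not\equiv0$, we have $|(\log\|v\|)'+\lambda|\le\|E\|/\|v\|$ and
\begin{equation}\label{f1}
\|v\|^2\lambda'\le\int\Big(2(HA-\nabla^2f)(\nabla v,\nabla v)+Pv^2\Big)-\|(S-\lambda)v\|^2+\|E\|^2 .
\end{equation}
In particular, if $2(HA-\nabla^2f)\le\frac\mu s g$ on the support of $u$, where $\mu=\mu(t)$, then
\begin{equation}\label{f2}
\lambda'\le\frac\mu s\lambda+\sup_{\operatorname{supp}u}\Big(\frac\mu sW+P\Big)+\frac{\|E\|^2}{\|v\|^2}.
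\end{equation}
\end{proposition}

\begin{proof}
Put $a=\frac12(\Delta f-H^2)$ and $\dot v=\cD v+av$. A direct computation gives $\dot v=-Sv+E$. Along $\cD$, the metric changes by $2(\nabla^2f-HA)$ and the area element by $2a$. Hence $\frac d{dt}\|v\|^2=2\langle v,\dot v\rangle$ and
\[
\frac d{dt}\langle Sv,v\rangle=2\langle Sv,\dot v\rangle+\int\Big(2(HA-\nabla^2f)(\nabla v,\nabla v)-2v\nabla v\cdot\nabla a-(\cD W)v^2\Big).
\]
Integrate the middle term by parts. Since $(S-\lambda)v\perp v$, we have $2\langle(S-\lambda)v,\dot v\rangle\le-\|(S-\lambda)v\|^2+\|E\|^2$, and \eqref{f1} follows. For \eqref{f2}, use $\|\nabla v\|^2=\lambda\|v\|^2+\int Wv^2$.
\end{proof}

All our weights satisfy $|W|+|\nabla f|\le s^{-C}$ for late $t$. We call the error \emph{negligible} if $\|E\|\le O(s^\infty)(\|v\|+\|\nabla v\|)$. In that case $\|E\|^2\le s(1+|\lambda|)\|v\|^2$ for late $t$, and an upper bound on $s\lambda$ implies $\|v\|\ge s^C$.

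\section{Type I singularities}\label{s3}

This section proves the following linear statement.

\begin{theorem}\label{typeI}
Let $M_t$ be a closed embedded flow and $\mathcal K\subset\R^{n+1}$ a compact set. Suppose that every singular point at time $T$ in $\mathcal K$ is compact, conical, or cylindrical of Type I. Let $u$ be supported in $\mathcal K$, with $u(\cdot,t)\not\equiv0$ for late $t$ and
\[
\|(\partial_t-\Delta-|A|^2)u\|\le O(s^\infty)(\|u\|+\|\nabla u\|).
\]
Then $\|u\|\ge s^C$ for late $t$.
\end{theorem}

In the statements of the next two lemmas, and in the proofs of Lemma \ref{cone} and Theorem \ref{typeI}, quantities at time $t$ are measured after the parabolic dilation which makes $s=1$.

\begin{lemma}\label{cyl}
Let $(x_0,T)$ be cylindrical of Type I, and put $W=|A|^2-\frac12H^2$. For $C_0$ large, let $\eta=C_0\tau^{-3/2}$, and let $\chi_0$ be the least eigenvalue of $\Theta=(1+\eta)g-2HA$. Then in a fixed ball about $x_0$, for late $t$ and all tangent vectors $Z$,
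\[
\chi_0\ge\eta/2,\qquad|\nabla A|^2+|W-\partial_tW|\le C\chi_0,\qquad\langle\nabla H^2,Z\rangle^2\le C\chi_0\,\Theta(Z,Z).
\]
\end{lemma}

\begin{proof}
A \emph{frame} is a shrinking cylinder with factor $S^k$ and extinction time $T'$, together with a point $x'$ on its axis, the vertex. In a frame we use $\tau'=-\log(T'-t)$ and $Y=(X-x')/\sqrt{T'-t}=(Y',y)\in\R^{k+1}\times\R^{n-k}$. We write nearby hypersurfaces as $|Y'|^2=2k(1+w)$. Then
\begin{equation}\label{weq}
\partial_{\tau'}w=Lw+Q(w)+O(|w|_{C^2}^3),\qquad L=\Delta-\tfrac12y\cdot\nabla+1 .
\end{equation}
Here $Q$ is quadratic, and $Q(w)=-\frac12|\nabla w|^2$ if $w$ depends only on $y$. In Gaussian $L^2$, the eigenfunctions of $L$ with nonnegative eigenvalue are
\begin{itemize}
\item the \emph{symmetry modes} $1$, $Y'_\alpha$, $y_iY'_\alpha$, induced by changes of frame;
\item $y_i$, with eigenvalue $\frac12$, and $y_iy_j-2\delta_{ij}$, with eigenvalue $0$.
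\end{itemize}
All other eigenvalues are at most $-1/n$.

\emph{Step 1: graphical estimate.} There is a large $\Lambda=\Lambda(n)$ with the following property. Suppose that at a time $\tau'_0$ the truncated distance to the cylinder has Gaussian $L^2$ norm at most $E\ll1$ over the rescaled flow. Suppose also that the flow has a single sheet near the vertex at time $\tau_0'+\Lambda-1$. Then, for $\Lambda\le\tau'-\tau'_0\le4\Lambda$ and $t<T$, the flow is a graph in $\{|Y|^2\le50\log(1/E)\}$, with
\begin{equation}\label{graph}
|w|_{C^8}\le CEe^{|y|^2/200}.
\end{equation}
(We only apply this when that ball lies in the Type I region.)

To see this, scale so that $\tau_0'=0$ and put $x'=0$. Let $X'$ be the component of $X$ normal to the axis, $\varrho=\sqrt{2k(T'-t)}$ and $d=|X'|-\varrho$. On any MCF,
\[
\Big|(\partial_t-\Delta)d-\frac{kd}{\varrho|X'|}\Big|\le\frac{|\nabla d|^2}{|X'|}.
\]
So a smooth truncation $\zeta$ of $|d|$ at a small height satisfies $(\partial_t-\Delta)\zeta^{3/2}\le C\zeta^{3/2}$. Apply the weighted monotonicity formula centred at $(X,t)$, and H\"older's inequality with exponents $4/3$ and $4$. This gives $\zeta(X,t)\le CEe^{C(n)|X|^2}$, where $|X|^2=e^{-\tau'}|Y|^2$. For $\Lambda$ large we obtain the $C^0$ form of \eqref{graph} from time $\Lambda-1$ on, in a slightly larger ball. At that time the Type I bound shows that the flow is a covering of the cylinder, hence a graph. Pseudolocality and Schauder estimates give \eqref{graph}.

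We cut $w$ off at the edge of the ball, which costs $O(E^5)$ in Gaussian $L^2$. After a change of frame of size $O(E)$, or a unit shift of the vertex, \eqref{graph} holds with $100$ in place of $200$. So the last two terms in \eqref{weq} have norms $O(E^2)$ and $O(E^3)$.

\emph{Step 2: a sequence of frames.} Fix a point $p\in M_{\bar t}$ near $x_0$, with $\bar t$ late. For $j\ge j_0\gg1$ we construct times $t_j\le\bar t$ and frames with extinction times $T_j$. Put $s_j=T_j-t_j$. The vertex will always be the foot of $p$ on the axis. We start from the tangent cylinder, at a time so late that the initial distance is below $j_0^{-3}$.

Given the $j$th frame, let $t_{j+1}$ be the time at which $\tau'$ has increased by $\Lambda$. Change the frame so as to cancel the symmetry modes of $w(t_{j+1})$ to first order, and move the vertex to the foot of $p$. By comparison with spheres, $p$ stays within $C\sqrt{s_j}$ of the vertex.

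In the $j$th frame at time $t_j$, let $c_j\cdot y+a_j(y,y)-2\tr a_j$ be the component of $w$ along the second list of eigenfunctions. Let $z_j$ be the norm of its stable component. If the distance at time $t_{j-1}$ is $O(E)$, then the symmetry modes at $t_j$, and the next change of frame, are $O(E^2)$. Projecting \eqref{weq} gives
\begin{equation}\label{rec}
\begin{gathered}
|c_{j+1}-e^{\Lambda/2}c_j|\le CE^2,\qquad z_{j+1}\le\tfrac12z_j+CE^2,\qquad|T_{j+1}-T_j|\le CE^2s_j,\\
|a_{j+1}-a_j+2\Lambda a_j^2|\le CE(|c_j|+z_j+E^2).
\end{gathered}
\end{equation}
For the last line, note that $Q(a(y,y))=-2a^2(y,y)$. The cross terms in $Q$ are estimated by moving derivatives onto the factor controlled by \eqref{graph}.

Put $E_j=|a_j|+|c_j|+1/j$, using the operator norm. As long as $E_j$ is small, induction shows that \eqref{rec} holds with $E=E_j$, that $z_j\le CE_j^2$, and that $\frac9{10}E_j\le E_{j+1}\le e^{0.6\Lambda}E_j$. The numbers $b_j=(T_j-T)/s_j<1$ are bounded below by the Type I assumption, and $b_{j+1}=e^\Lambda b_j+O(E_j^2)$.

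\emph{Step 3: no earlier extinction.} We claim that
\begin{equation}\label{pos}
b_j+c_j\cdot y+a_j(y,y)\ge-CE_j^{3/2}\qquad\text{for }|y|\le1 .
\end{equation}
Shift the vertex by $\sqrt{s_j}\,y$ and cancel the symmetry modes. The new extinction time is $T_j+s_j(c_j\cdot y+a_j(y,y)+O(E_j^2))$. Run the construction from this frame, without reference to $p$. After $i$ steps, \eqref{rec} holds with $E=CE_je^{0.6i\Lambda}$. This is still small when $e^{i\Lambda}$ first exceeds $E_j^{-3/2}$, and we stop then, or earlier if the next time would pass $T$. The extinction time has moved by at most $Cs_jE_j^2e^{0.2i\Lambda}\le Cs_jE_j^{3/2}$. If we stopped early, it exceeds $T$. Otherwise the Type I bound shows that it is at least $T-Cs_jE_j^{3/2}$. This proves \eqref{pos}.

\emph{Step 4: the size of $E_j$.} Fix $\delta$ small, and then $j_0$ large. Suppose first that $b_j\le\delta E_j$ at all steps so far. Then \eqref{pos} gives $|c_j|\le3\sqrt\delta E_j$ and $a_j\ge-2\delta E_j$. If $\mu_j$ is the positive part of the top eigenvalue of $a_j$, it follows that $E_j\le2(\mu_j+1/j)$. By \eqref{rec},
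\[
\mu_{j+1}\le\mu_j-\Lambda\mu_j^2+j^{-2}.
\]
Thus $\mu_j\le1/j$ and $E_j\le4/j$.

If $b_j>\delta E_j$ for the first time at $j=j_1$, then this inequality persists, because $b_{j+1}\ge e^{0.9\Lambda}b_j$. Since $b_j<1$, we get $E_j\le E_{j_1}b_{j_1}^{-2/3}\le Cj_0^{-1/3}$. So $E_j$ always stays small, and the construction reaches $\bar t$.

\emph{Step 5: conclusion.} Let $t_{j+1}\le\bar t<t_{j+2}$, and use the $j$th frame. By interior estimates, near $y=0$ the function $w$ agrees in $C^6$, up to $O(E_j^2)$, with the solution of $\partial_{\tau'}w=Lw$ determined by $a_j,c_j$. To first order, the $k$ large eigenvalues of $2(T_j-t)HA$ equal $1-w-\Delta w$. At $y=0$ the terms in $a_j$ cancel. Put $b=(T_j-T)/(T_j-\bar t)$, which is comparable to $b_j$. In the units $s=1$ we find at $p$
\[
\chi_0=b+\eta+O(E_j^2),\qquad W-\partial_tW=bW+O(E_j^2),\qquad|\nabla A|=O(E_j).
\]
The other eigenvalues of $HA$ are $O(E_j)$, and the component of $\nabla H^2$ along the large eigenspaces is $O(E_j^2)$. In the first case of Step 4, $E_j\le C/\tau$ and $b\ge-C\tau^{-3/2}$. In the second, $b\ge cE_j$. In both cases $\chi_0\ge c(|b|+E_j^2)+\eta/2$, and the lemma follows.
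\end{proof}

At a compact or conical point $(0,T)$ we use two known facts \cite{Sch}, \cite[Section 9]{CS}. First, $|A|\le C/(|X|+\sqrt s)$ in a fixed ball, in the original units. Second, the Gaussian area of the rescaled flow exceeds that of the shrinker by at most $C\tau^{-1-c}$.

Let $\phi=H-\frac12\langle X,\nu\rangle$ on the rescaled flow. It solves a linear parabolic equation, and its squared Gaussian norm is the rate of decrease of Gaussian area. By interior estimates and Cauchy--Schwarz on dyadic time intervals, $\int_\tau^\infty\|\phi\|_{C^l(B_R)}\le C\tau^{-c}$ for all $l,R$. In particular, the rescaled flow converges on compact sets at a polynomial rate.

\begin{lemma}\label{cone}
Let $(0,T)$ be compact or conical. There are $R$, a bounded weight $f$ supported in the \emph{core} $\{|X|\le2R\sqrt s\}$, and a function $0\le\chi\le\frac12$ on the core, equal to $\frac12$ on its boundary, such that on the core
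\[
g-2HA+2\nabla^2f\ge(\chi-\eta)g,\qquad|\nabla\chi|^2\le C\chi,\qquad|W+P|\le\eta+C_a\chi^a\quad(0<a<1).
\]
Here $\eta(\tau)\to0$ and $\int_\tau^\infty\eta\le C\tau^{-c}$. Outside the core, in a fixed ball, $2HA\le g/4$.
\end{lemma}

\begin{proof}
Let $r=|X|$. Choose $\chi(r)$ smooth and nondecreasing, equal to $0$ on $[0,R]$, to $e^{-1/(r-R)}$ just beyond $R$, and to $\frac12$ on $[2R,\infty)$. Let $f=-r^2/4+\psi(r)$, where $\psi'=r\chi$ and $f(2R)=0$. For $\psi$ constant we have $g-2HA+2\nabla^2f=-2\phi A$ and $\Delta f-H^2=-\frac n2-H\phi$, and $\cD$ follows the rescaled flow. So in that case $W+P=O(|\phi|_{C^2})$. In general, for $R$ large, $\nabla^2\psi\ge\chi(g-\langle X,\nu\rangle A)\ge\frac12\chi g$ on the core. The contribution of $\psi$ to $W+P$ is at most $C\sum_{i\le3}|\chi^{(i)}|\le C_a\chi^a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{typeI}]
There are finitely many compact and conical points in $\mathcal K$, and finitely many balls from Lemma \ref{cyl} cover the other singular points. Let $\eta$ dominate the functions in both lemmas. Take $f,\chi$ from Lemma \ref{cone} in the cores. Elsewhere put $f=0$ and $\chi=\min(\chi_0,\frac12)$. Then $|\nabla\chi|^2\le C\chi$, and $W,P$ are bounded. Away from the singular set, $\chi=\frac12$ for late $t$.

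Let $U=s\lambda$, and normalise $\|v\|=1$. By \eqref{f1}, up to a negligible error,
\[
\frac{dU}{d\tau}\le-\int(g-2HA+2\nabla^2f)(\nabla v,\nabla v)+\int(W+P)v^2-\|(S-U)v\|^2 .
\]
Near the cylindrical points, $W+P=W-\partial_tW-\frac12\Delta H^2$. Integrate the last term by parts, using a fixed cutoff whose transition region is regular. By Lemma \ref{cyl}, $|v\,\nabla H^2\cdot\nabla v|\le\frac12\Theta(\nabla v,\nabla v)+C\chi v^2$. For large $U$ we obtain
\[
\frac{dU}{d\tau}\le-\frac12\int\chi|\nabla v|^2+C\int\chi v^2+C_a\int_{\rm cores}\chi^av^2-\|(S-U)v\|^2+C\eta U .
\]
Pairing $(S-U)v$ with $\chi v$ gives
\[
U\int\chi v^2\le2\int\chi|\nabla v|^2+C\int\chi v^2+\|(S-U)v\|^2.
\]
Also $C_a\chi^a\le U\chi/16+C_a'U^{-a/(1-a)}$. So for every $N$, and $U$ large,
\begin{equation}\label{U}
\frac{dU}{d\tau}\le C\eta U+C_NU^{-N}\int_{\rm cores}v^2-cZ,\qquad Z=\|(S-U)v\|^2+\int\chi(|\nabla v|^2+v^2).
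\end{equation}
In particular, $U\le C_\eps\tau^\eps$ for every $\eps>0$.

Suppose that $U$ is unbounded above. For large $B$, it then crosses $[B,2B]$ upwards at times $\tau\ge c_\eps B^{1/\eps}$. On each rescaled ball $B_{3R}$ around a core, the operator $S$ converges at the rate $\tau^{-c}$ to an operator on the shrinker. By Weyl's law, $[B,2B]$ contains an interval $I$ of length $B^{-n}$ at distance at least $2B^{-n}$ from the Dirichlet spectra of these finitely many limits. If $\eps$ is small, then during the crossing $I$ is at distance at least $B^{-n}$ from the Dirichlet spectra of $S$.

Apply the resolvent bound to $v$, cut off between $B_{2R}$ and $B_{3R}$, where $\chi=\frac12$. For $U\in I$ this gives $\int_{\rm cores}v^2\le CB^{2n}Z$. With $N=2n+1$, \eqref{U} becomes $dU/d\tau\le C\eta U$ on $I$. So $U$ can increase inside $I$ by at most $CB\tau^{-c}<B^{-n}$, a contradiction. Thus $s\lambda$ is bounded above, and the theorem follows.
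\end{proof}

\section{Degenerate neckpinches}\label{s4}

Let $(0,T)$ be a neck singularity. Put $k=n-1$, and write $\R^{n+1}=\R\times\R^n$, with the $x$-axis as the axis of the tangent cylinder. By comparison with spheres, there is $r_1$ such that for late $t$ the flow avoids $[-r_1,r_1]\times(B_{2r_1}\setminus B_{r_1/2})$. The \emph{slice} at $x$ is $M_t\cap(\{x\}\times B_{r_1})$. When it is a convex hypersurface of $\R^n$, we write its support function as
\begin{equation}\label{h}
h(x,\theta,t)=\gamma\cdot\theta+\sqrt{2k\rho}\,\Big(\sqrt{1+(p\cdot\theta)^2}+q\Big),\qquad p=\gamma_x,\quad\theta\in S^k .
\end{equation}
Here $\gamma$ and $\rho$ depend on $(x,t)$, and $q$ is orthogonal to the spherical harmonics of degree at most one. We measure $q$ in $H^l(S^k)$, for a fixed $l>k/2+5$. On a tilted shrinking cylinder, $q=0$ and $\cT:=t+\rho$ is the extinction time.

\begin{theorem}\label{structure}
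Suppose that $(0,T)$ is of Type II. After possibly reflecting $x$, there are an integer $m\ge3$, a number $\alpha<0$, and a polynomial curve $\Gamma:\R\to\R^n$ with $\Gamma(0)=\Gamma'(0)=0$, such that the following holds. Put
\[
\cT_0=\alpha x^m,\qquad\ell=|x|+s^{1/m},\qquad J=\ell^{m-1}/\sqrt\rho,\qquad\omega=\ell^c+J .
\]
For every small $J_0$ there is $r_0$ such that, for late $t$, each nonempty slice with $|x|\le r_0$ lies within $C\ell^{m/2}$ of $\Gamma(x)$, has $\cT_0(x)\ge-2s$, and is of one of two kinds.

\emph{(Neck)} $J\le J_0$, and $h$ extends holomorphically to the disc of radius $c\sqrt\rho/J$ about $x$. On this disc $\rho$ varies by a factor close to $1$, $\|q\|\le C\omega$ and $|p-\Gamma'|\le C\omega J$. At $x$,
\[
\rho=s+\cT_0+O(\ell^{m+c}),\qquad\rho_x=\cT_0'+O(\omega\ell^{m-1}),\qquad\rho_{xx}=\cT_0''+O(\omega J^2).
\]
The constants here do not depend on $J_0$.

\emph{(Cap)} $\cT_0(x)=-(1+o(1))s$. As $t\to T$, the dilations of the flow by $1/|\cT_0'(x)|$ about points of such slices subconverge smoothly to a bowl soliton moving with unit speed along the axis, towards the origin.
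\end{theorem}

Theorem \ref{rate} follows, since the outermost nonempty slice with $x>0$ is a cap slice.

We need two lemmas, which are proved in the Appendix. For a small constant $\eta$, let $\Omega(x_1,L)\subset\mathbb C$ be the union of the discs of radius $\eta(L-|x-x_1|)$ centred at real $x$ with $|x-x_1|<L$. This is a convex set. Given a scale $\sigma>0$, put $V=(\rho/\sigma-1,p,q)$. We say that the flow is an \emph{$\eps$-neck of scale $\sigma$ on $\Omega$} if its slices at the real points of $\Omega$ are convex hypersurfaces, $h$ extends holomorphically to $\Omega$, and $|V|\le\eps$ there.

The first lemma says that the slices evolve almost independently. Fix a point, a holomorphic coordinate $\zeta$ centred at it, and an integer $N'\ge0$. Let $w_j>0$ be weights which do not increase with time, with $w_0=1$ and $w_{i+j}\le w_iw_j$. For $F=\sum F_j\zeta^j$, set
\[
[F]=\sum_{j\le N'}w_j|F_j|,\qquad[F]_2^2=\sum_{j\le N'}w_j^2|F_j|^2,\qquad I=\sum_{i=1}^3\sigma^{i/2}[\partial_x^iV].
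\]

\begin{lemma}\label{ode}
There are $\eps_*,c,C$, depending only on $n$, such that $[V]+I\le2\eps_*$ implies
\[
[\cT_t]+\sqrt\sigma[\gamma_t]\le C([q]+I),\qquad\sigma[p_t]\le CI,\qquad\sigma\frac d{dt}[q]_2^2\le-c[q]_2^2+CI^2 .
\]
\end{lemma}

\begin{lemma}\label{hol}
There is $\Lambda$ such that, for every small $\eta$, some $\eps\in(0,\eps_*)$ has the following property. Suppose that the flow is an $\eps$-neck of scale $\sigma$ on $\Omega(x_1,L)$ at time $t_0$. Then it is an $\eps_*$-neck of scale $\sigma-(t-t_0)$ on $\Omega(x_1,L-\Lambda\sqrt\sigma)$ at all times $t<T$ with $\sigma/4\le t-t_0\le3\sigma/4$.
\end{lemma}

These lemmas give a continuity method. Suppose that the flow has so far been an $\eps$-neck on a shrinking family of domains. Lemma \ref{hol}, applied from the time when the scale was twice as large, extends the solution in time and to a larger domain. If the margin between the two domains is $d\gg\sqrt\sigma$, Cauchy's estimates give $I\le C\sqrt\sigma/d$ for $N'=0$. Lemma \ref{ode} then applies at each point, and it only remains to improve the bound $|V|\le\eps$.

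\begin{proof}[Proof of Theorem \ref{structure}]
By \cite[Theorem 1.4]{SWX2}, the graph function of the rescaled flow either is asymptotic to a positive multiple of $(y^2-2)/\tau$, or decays exponentially in Gaussian $L^2$. In the first case the singularity is of Type I \cite[Theorem 1.9]{SX}. So, taking $\sigma=s$ in Steps 1--4, we have $|V|\le Cs^c$ for real $|x|\le\sqrt s$. Write $b=\rho/s-1=(\cT-T)/s$, so that $b_\tau-b=\cT_t$.

\emph{Step 1: a first disc.} For some $c_0\in(0,\frac16)$ and late $t$,
\begin{equation}\label{disc}
|V|\le s^{c_0}\qquad\text{on the complex disc }|x|\le2s^{1/2-c_0}.
\end{equation}
By interior analytic regularity, the rescaled solution converges to the cylinder on a fixed complex neighbourhood of each real interval. Choose $\eta$ so small that, for late $t$, the flow is an $\eps$-neck on $\Omega(0,R\sqrt s)$ with $R=100\Lambda$.

Whenever this holds for some $R\ge100\Lambda$, apply Lemma \ref{hol}. On $0.99\,\Omega(0,(R-\Lambda)\sqrt s)$, the segment where $|V|\le Cs^c$ has harmonic measure at least $c/\log R$. The two constants theorem gives $|V|\le Ce^{-c\tau/\log R}$ there. This is less than $\eps$ if $\log R\le c_1\tau$, for $c_1$ small. Meanwhile the rescaled size of the domain has grown by a factor of at least $1.1$. So we eventually reach, and keep, $R=e^{c_1\tau}$. On the disc of rescaled radius $e^{c_1\tau/2}$ the harmonic measure is bounded below, which proves \eqref{disc}.

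\emph{Step 2: an almost fixed domain.} Fix $\tau_1$ large. Put
\[
L_1=e^{-(1/2-c_0)\tau_1},\qquad\Omega_\tau=\Omega\big(0,\tfrac12L_1(1+\tau_1/\tau)\big),\qquad\Omega^+_\tau=\Omega_{\tau-1/4}.
\]
We run the continuity method from $\tau_1$, for as long as $|b|\le\eps/2$ on $\Omega_\tau$. Even on $\Omega^+_\tau$ the margin is at least $cL_1\tau^{-2}$, so $I\le C\tau^2s^{c_0}$. By Lemma \ref{ode}, Cauchy's estimates and \eqref{disc},
\begin{equation}\label{plus}
|b|\le1,\qquad\|q\|\le s^c,\qquad|p|+L_1|p_x|\le Ce^{-c\tau_1}\qquad\text{on }\Omega_\tau^+ .
\end{equation}
If this continues for all $\tau$, the flow collapses onto an arc at the Type I rate. Hence there is a first time $\tau_*$ at which $\sup_{\Omega_{\tau_*}}|b|=\eps/2$.

\emph{Step 3: finite order.} Let $\Phi$ map the unit disc conformally onto $\Omega^+_{\tau_*}$, with $\Phi(0)=0$. From now on we expand in $\zeta=\Phi^{-1}(x)$. By convexity, $|\Phi'|\ge cL_1$, and $\Omega_{\tau_*}$ lies within hyperbolic distance $C\log\tau_*$ of $0$. Thus it lies in $\{|\zeta|\le1-\tau_*^{-C}\}$. Since $|b_j|\le1$, there is an integer $N$, comparable to a fixed power of $\tau_*$, such that
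\[
\max_{j\le N}|b_j(\tau_*)|>\kappa:=N^{-2}.
\]
Put $r_+=s^{1/2-c_0}/(2L_1)$ and $r_-=s^{c_0/2}r_+$. By \eqref{disc} and the Schwarz lemma,
\begin{equation}\label{crude}
|V_j|\le s^{c_0}r_+^{-j}\qquad\text{for all }j\ge0,\ \tau\ge\tau_*.
\end{equation}
We use Lemma \ref{ode} with $N'=\lceil N(1+1/c_0)\rceil$ and
\[
w_j=r^{\min(j,N)}\,r_-^{\max(j-N,0)},
\]
where $r=r(\tau)$ is defined as follows. At $\tau_*$, let $r<1$ be the largest number with $r^j|b_j|\le\kappa$ for all $j\le N$. Let $m$ be an index where equality holds. Then let $(\log r)_\tau=-1/m$. Whenever $w_j|b_j|$ reaches $2\kappa$ for some $j<m$, replace $m$ by $j$.

We claim that for all $\tau\ge\tau_*$,
\begin{equation}\label{boot}
[V]\le\eps_*,\qquad w_m|b_m|\ge\kappa/2 .
\end{equation}
The second inequality and \eqref{crude} imply $m\ge1$ and $r>r_+$. So while \eqref{boot} holds, the construction makes sense and the weights are submultiplicative.

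At $\tau_*$ we have $[b]\le(N+1)\kappa+2r_-$ and $[q]\le(N'+1)s^c$. Moreover $[p]\le Ce^{-c\tau_1}$. This follows from \eqref{plus} and Hardy's inequality $\sum_{j\ge1}|F_j|\le C\|F'\|_{H^1}$, because $\|\Phi'\|_{H^1}\le CL_1$. (Here $H^1$ is the Hardy space.)

Assume \eqref{boot} up to some time. For $j>N'$, \eqref{crude} gives $w_j|V_j|\le s^{-N/2+c_0(j-N)/2}\le1$. This controls the three extra coefficients which enter $I$. Now $\partial_x=(\Phi')^{-1}\partial_\zeta$, $w_j/w_{j+1}\le1/r_-$ and $\sqrt s/(L_1r_-)=2s^{c_0/2}$. Hence $I\le N^Cs^{c_0/2}$. As $N$ is polynomial in $\tau_*$, Lemma \ref{ode} yields
\[
[q]+[p_\tau]+[b_\tau-b]\le s^c .
\]
Consequently
\begin{equation}\label{coef}
(w_jb_j)_\tau=\big(1+(\log w_j)_\tau\big)w_jb_j+e_j,\qquad\sum_{j\le N'}|e_j|\le s^c .
\end{equation}
The factor in brackets is zero for $j=m$ and negative for $j>m$. The total error $\int_{\tau_*}^\infty s^c\,d\tau$ is much smaller than $\kappa$. For $j<m$, we have $w_j|b_j|\le2\kappa$ by construction. Thus $[b]\le4/N$ and $w_m|b_m|\ge3\kappa/4$, while $[p]$ and $[q]$ stay small. This improves \eqref{boot} and proves the claim.

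The index $m$ only decreases, so it is eventually constant, and then $r$ is a constant multiple of $s^{1/m}$. Since $r>r_+$, we have $m\ge3$. By \eqref{coef}, $w_mb_m$ converges to a nonzero limit at the rate $s^c$. For $j<m$, the bounded quantity $w_jb_j$ has a positive growth exponent in \eqref{coef}, so it is $O(s^c)$. We now return to the coordinate $x$. For some real $\alpha\ne0$, the Taylor coefficients of $\cT-T-\alpha x^m$ at $0$ of degree $j\le m$ are $O(s^{1-j/m+c})$.

\emph{Step 4: the scale $s^{1/m}$.} Restart from \eqref{disc} at a later time $\tau_2$, with the domains $\Omega(0,L)$, $L=\kappa_1s^{1/m}$. Here $\kappa_1$ is chosen so that $L=s^{1/2-c_0}$ at $\tau_2$. Note that $\kappa_1\to0$ as $\tau_2\to\infty$. The margin is comparable to $L$. So while $|b|\le\eps/2$, we have
\[
\|q\|\le Cs^c,\qquad|\cT_\tau|\le Cs^{1+c},\qquad|\gamma_\tau|\le Cs^{1/2+c},
\]
with constants independent of $\tau_2$, and we may assume $c<1/m$.

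A bounded holomorphic function $F$ on $\Omega(0,L)$ differs from its Taylor polynomial of degree $d$ by at most $C_d(|x|/L)^{d+1}\sup|F|$. Apply this with $d=m$ to $\cT(\tau_2)-T$ and to $\cT_\tau$ at each later time, and integrate. Together with Step 3, this gives
\begin{equation}\label{prof}
\cT=T+\alpha x^m+O(s^{1+c})\qquad\text{on }\Omega(0,L).
\end{equation}
For $\tau_2$ large, \eqref{prof} improves $|b|\le\eps/2$, so it holds for all later times. Apply the same argument to $\gamma$, with $d=\lfloor m(\frac12+c)\rfloor$, where $c$ is chosen so that $m(\frac12+c)\notin\mathbb Z$. The Taylor coefficients of degree at most $d$ converge, and we obtain a polynomial $\Gamma$ with $\gamma=\Gamma+O(s^{1/2+c})$. By \eqref{disc} and the choice of origin, $\Gamma(0)=\Gamma'(0)=0$. Cauchy's estimates now give the neck alternative for $|x|\le L/2$.

\emph{Step 5: away from the centre.} Fix a small $x_1\ne0$, and let $t_1$ be the time when $L=4|x_1|$. For $t\ge t_1$, $\ell$ is comparable to $|x_1|$. Continue with the scale $\sigma(t)=\rho(x_1,t)$ and the domains $\Omega(x_1,\eps_1\sigma/|x_1|^{m-1})$, where $\eps_1$ is small and fixed. Then $I\le CJ$, and $J$ is comparable to $|x_1|^{m-1}\sigma^{-1/2}$. By Lemma \ref{ode},
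\[
\|q\|+|\cT_t|+\sqrt\sigma|\gamma_t|\le C|x_1|^c\big(\sigma/\sigma(t_1)\big)^c+CJ .
\]
The integral of the right side with respect to $\log(1/\sigma)$ is $O(\omega)$. Differentiate in $x$ by Cauchy's estimates, and integrate in time from $t_1$. This gives all the estimates in the neck alternative. The estimate for $\rho_x$ holds on the whole domain, and shows that $|\rho/\sigma-1|\le m2^m|\alpha|\eps_1+C\omega\le\eps/2$. So the continuity method runs until either $t=T$ or $J=J_0$.

If $\alpha x_1^m>0$, then $\rho\ge c\ell^m$ and $J\le C\ell^{m/2-1}$, so it runs until $T$. If this happens on both sides, the singularity is of Type I. So we may assume $\alpha<0$. If $\alpha x_1^m<0$, then $J=J_0$ at a time $t(x_1)<T$, at which $s=(1+o(1))|\cT_0(x_1)|$.

\emph{Step 6: the caps.} Dilate by $1/|\cT_0'(x_1)|$ about the centre of the slice at time $t(x_1)$, and let $x_1\to0$. A subsequence converges to an ancient unit-regular integral Brakke flow. By Step 5, its blow-down is a multiplicity one neck, with $|\rho_x|\to1$ as $t\to-\infty$. By the classification in \cite{CHH,CHHW}, such a flow is a shrinking cylinder, an ancient oval or a bowl. Step 5 also shows that the slice at rescaled distance $X\gg1$ towards the origin survives for a time comparable to $X$. So the limit is eternal, hence a bowl. Its speed is $1$, because $|\rho_x|\to1$. The convergence is smooth by local regularity.

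Comparison with spheres keeps the slice at $x_1$ within bounded rescaled distance of the axis of this bowl. So the slice is empty after a bounded rescaled time. It stays empty, because the flat disc $\{x_1\}\times B_{r_1}$ is a barrier. This proves the cap alternative.
\end{proof}

\section{Weights at a degenerate neckpinch}\label{s5}

We keep the setting of Theorem \ref{structure}. Let $\xi$ be the signed arclength, along the graph of $\Gamma$, of the nearest point on that graph. It is a smooth function near $0\in\R^{n+1}$. We use the weights
\[
f=-\frac{\beta\xi^2}{4s}\quad(m\text{ even}),\qquad f=\frac\delta s\Big(3(s/|\alpha|)^{1/m}-\xi\Big)^{2-\iota}\quad(m\text{ odd}).
\]

\begin{proposition}\label{weights}
The following hold on $\{|x|\le r_0\}$ for late $t$.
\begin{enumerate}
\item[(a)] Let $m$ be even. There are $1<\beta<\mu<\frac32$ such that $2(HA-\nabla^2f)\le\frac\mu sg$ and $\frac\mu sW+P\le Cs^{3/m-3}$.
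\item[(b)] Let $m$ be even, $\beta=1$ and $\eps>0$. There is $c>0$ such that, with $\mu=1+s^c$, we have $2(HA-\nabla^2f)\le\frac\mu sg$ and $\frac\mu sW+P\le Cs^{c-2}$ on $\{|\xi|\le s^{1/m+\eps}\}$.
\item[(c)] Let $m$ be odd, and let $\iota,r_0$ be small. For each $\delta\in(0,1]$ there is $c_\delta>0$ such that $2(HA-\nabla^2f)\le\frac5{4s}g$, $W\le Cs^{-2}$, and
\[
\frac\mu sW+P\le-c_\delta s^{-7/3}\qquad\text{for }\tfrac54\le\mu\le2+c_\delta .
\]
\end{enumerate}
\end{proposition}

We first record the geometry of the neck slices. Put $\nu_\xi=\langle D\xi,\nu\rangle$, where $D$ is the ambient derivative.

\begin{lemma}\label{geom}
On a neck slice, $k$ principal curvatures equal $(1+O(\omega))(2k\rho)^{-1/2}$. The remaining one, $\kappa_1$, has its direction within $O(\omega)$ of $\nabla\xi$. Moreover $|\nabla A|/H^2+|\nabla^2A|/H^3=O(\sqrt\omega)$, and
\begin{gather*}
\nu_\xi=-H\cT_0'+O(\omega J),\qquad|\nabla\nu_\xi|\le CJH,\qquad\Delta\nu_\xi=O(\omega JH^2),\\
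\partial_t\nu_\xi,\ \ \nabla\xi\cdot\nabla H,\ \ \sqrt k\,\nabla\xi\cdot\nabla|A|\ =\ \frac{\nu_\xi}{2\rho}+O(\omega JH^2),\\
\kappa_1,\ \ \nabla\xi\cdot\nabla\nu_\xi\ =\ \frac{\nu_\xi^2}{2\rho H}-H\cT_0''+O(1+\omega J^2H).
\end{gather*}
\end{lemma}

\begin{proof}
Use the parametrisation $X(x,\theta)$ from the Appendix, and put $r=\sqrt{2k\rho}$. By Cauchy's estimates,
\[
X_x=(1,\Gamma')+(0,r_x\theta)+O(\omega J),\qquad h_{xx}=r_{xx}+O(1+\omega J^2H).
\]
Also $D\xi=(1,\Gamma')/\sqrt{1+|\Gamma'|^2}+O(\ell^{m/2})$, and $\ell^{m/2}\le C\ell J$. Hence $\nu_\xi=-r_x+O(\omega J)$ and $\nabla\xi=(1+O(\omega))X_x+O(\omega J)$. The principal curvatures and $A(\nabla\xi,\cdot)$ are read off from \eqref{sff}.

For fixed $\theta$, the functions $H$ and $\sqrt k|A|$ extend holomorphically to half the disc, where they equal $(1+O(\omega))k/r$. Cauchy's estimates give their derivatives along $X_x$. The bounds on $\nabla A$ and $\nabla^2A$ follow by interpolation. The rest follows from $\nabla\nu_\xi=A(\nabla\xi)+O(1)$, $\partial_t\nu=\nabla H$ and $\Delta\nu=\nabla H-|A|^2\nu$.
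\end{proof}

\begin{lemma}\label{bowl}
On the unit speed bowl with height function $z$, the weight $f=\sigma z$ has $P<0$ for every constant $\sigma\ge3$.
\end{lemma}

\begin{proof}
On the bowl, $\Delta z=\partial_tz=H^2$ and $|\nabla z|^2=1-H^2$. On geometric quantities, $\cD=(\sigma-1)\nabla z\cdot\nabla$. Using $\Delta H+\nabla z\cdot\nabla H+|A|^2H=0$, we get
\[
-\frac P{\sigma-1}=|A|^2H^2-|\nabla H|^2+\nabla z\cdot\nabla|A|^2-\frac{\sigma(\sigma-2)}4\nabla z\cdot\nabla H^2 .
\]
Let $aH$ and $bH$ be the radial and rotational principal curvatures, so that $a,b>0$ and $a+kb=1$. Put $e=b-a$ and $Y=a(1-H^2)/H^2$. Then $\nabla z\cdot\nabla H=-YH^3$ and $\nabla z\cdot\nabla(bH)=-ebH^3$. Hence
\[
-\frac P{(\sigma-1)H^4}=a^2+kb^2-2kbe^2+\Big(\frac{\sigma(\sigma-2)}2-3a\Big)Y .
\]
As a function of the distance $r$ to the axis, $b$ satisfies $b(0)=1/n$ and
\[
rb'=(1+r^2b^2)(1-kb)-b=Y-e .
\]
We have $b'>0$ for small $r>0$, and $b''=2b^2a>0$ at any later zero of $b'$. So $b'>0$ for all $r>0$. It follows that $a\le\frac12$ and $Y\ge e\ge0$. If $k\ge2$, the last term above is nonnegative and $2kbe^2\le kb^2$. If $k=1$, the whole expression is at least $\frac12+e^2-e^3>0$.
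\end{proof}

\begin{proof}[Proof of Proposition \ref{weights}]
Let a dot denote the time derivative at fixed $\xi$. Put $K=-f_\xi$, $Z=K\nu_\xi$ and $\sigma=Z/H$. Since $\nabla^2\xi=D^2\xi-\nu_\xi A$ and $\partial_t\xi=-H\nu_\xi$,
\begin{gather}
HA-\nabla^2f=(H-Z)A+KD^2\xi-f_{\xi\xi}\,d\xi^2,\label{hess}\\
\Delta f-H^2=H(Z-H)+f_{\xi\xi}|\nabla\xi|^2-K\tr_MD^2\xi .\label{lap}
\end{gather}
Also $W=W_0+W_1+W_2$, where
\[
W_0=\tfrac12\dot f+\tfrac14K^2,\quad W_1=|A|^2-\tfrac14H^2-\tfrac14(Z-H)^2,\quad W_2=\tfrac14K^2(|D\xi|^2-1).
\]
Put $\bar K=\ell/s$ for even $m$, and $\bar K=\delta\ell^{1-\iota}/s$ for odd $m$. At fixed $\xi$, we have $|\partial_\xi^i\partial_t^jf|\le C\bar K\ell^{1-i}s^{-j}$. For even $m$, $\ell$ is comparable to $s^{1/m}$ on the whole region. Set
\[
\cE=\bar K^3+\bar K^2\ell/s,\qquad\cD_0W_0=\dot W_0-K\partial_\xi W_0 .
\]
For late $t$ we have $\bar K\ell^2\ge1$, $s^{-2}\le\cE$ and $|A|\le C\ell/s$. Furthermore,
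\begin{equation}\label{Dxi}
\cD\xi=-K+O(H|\nu_\xi|+|K|\nu_\xi^2+|K|\ell),\qquad\partial_\xi W_0=O(\bar K/s+\bar K^2/\ell).
\end{equation}
It follows that $|W_2|/s+|\cD W_2|\le C\cE$. We claim, for the weights in (a) and (c), that
\begin{equation}\label{claim}
W\le W_0+Cs\cE,\qquad P\le-\cD_0W_0+C\cE,
\end{equation}
and that the Hessian bounds hold. We take $\beta\in[1.48,1.5)$ and a small constant $\eps_2$, and consider three regions.

\emph{Neck slices with $\rho\ge\eps_2\ell^m$.} Here $H^2\sim\ell^{-m}\le1/s$, $J\sim\ell^{m/2-1}$, $JH\sim1/\ell$ and $\omega\le C\ell^c$. Lemma \ref{geom} gives
\[
|\cD W_1|\le C(H^2+\bar K^2J^2)(1/s+\bar K/\ell)+C(H+\bar KJ)\bar K^2\le C\cE,
\]
where we used $m\ge3$. By \eqref{lap}, $|\Delta(\Delta f-H^2)|\le C(H^4+\bar KH^2/\ell)\le C\cE$. By \eqref{Dxi}, $|\cD W_0-\cD_0W_0|\le C\cE$. Since $W_1\le|A|^2$, this proves \eqref{claim}.

The $k$ rotational eigenvalues of $2(H-Z)A$ are $(1+O(\ell^c))(1-\sigma)/(s+\cT_0)$, where
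\[
\sigma=-K\cT_0'+O(\bar K\ell^{m-1+c}).
\]
Both weights satisfy $-K\cT_0'\ge\max(-\cT_0/s,0)$. So these eigenvalues are at most $(1+C\ell^c)/s+C\bar K\ell^{c-1}$. The remaining eigenvalue is $O(\ell^c/s+\bar K)$. Take $\iota<\min(c,\frac12)$ and $r_0$ small. Then \eqref{hess} gives the Hessian bounds, for any $\mu>\beta$ in (a). Here we use that $f_{\xi\xi}>0$ for odd $m$, and that $\nabla\xi$ is almost the $\kappa_1$ direction for even $m$.

\emph{Neck slices with $\rho\le\eps_2\ell^m$.} Here $\cT_0$ is close to $-s$. So $\sigma$ is close to $\beta m/2$ for even $m$, and $\sigma\to\infty$ for odd $m$. In both cases $\sigma\ge2.9$. Since $|A|^2/H^2$ is close to $1/k\le1$, we get $W_1\le-c\sigma^2H^2$.

Write $\epsilon=\sqrt\omega+\eps_2$, and note that $|\cT_0''|\le C\eps_2J^2$. By Lemma \ref{geom}, each of the functions $F=H,|A|,Z$ satisfies
\[
\cD F=\big(1-\sigma+O(\epsilon\sigma)\big)\frac F{2\rho},
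\]
with an additional error $O(\bar K^2)$ when $F=Z$. Therefore
\[
\cD W_1=(1-\sigma)W_1/\rho+O(\epsilon\sigma^3H^4+\bar K^3)\ge c\sigma^3H^4-C\cE,
\]
once $J_0$ and $\eps_2$ are small. By \eqref{lap} and \eqref{Dxi}, both $\Delta(\Delta f-H^2)$ and $\cD W_0-\cD_0W_0$ are $O(\epsilon\sigma^3H^4+\cE)$. This proves \eqref{claim}. Lemma \ref{geom} also gives $A\ge-Cg$, so $(H-Z)A\le C\bar Kg$, and the Hessian bounds follow. We now fix $J_0$ and $\eps_2$.

\emph{Cap slices.} After dilation, these are close to a fixed compact part of the bowl. So $0<A\le Hg$, and $\sigma$ tends to $\beta m/2$ or to $\infty$. This gives the Hessian bounds and $W_1\le0$.

In the dilated picture, $\cD_0W_0$ and all the terms of $P$ which involve second or higher ambient space-time derivatives of $f$ are $O(\sigma^3\ell^{m-2})$. This is $o(\sigma)$, because $\sigma\le C\ell^{-\iota}$. So it suffices to prove $P\le-c\sigma$ when $f=\sigma z$, with $\sigma$ constant and $z$ a linear function close to the height function of the bowl. For even $m$, this follows from Lemma \ref{bowl} and compactness, provided $\beta<\frac32$ is close enough to $\frac32$.

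For odd $m$, write $-P=a_3\sigma^3+a_2\sigma^2+a_1\sigma+a_0$. Here $a_0=O(1)$, and
\[
a_3=\tfrac12\nabla^2z(\nabla z,\nabla z)\ge c|\nabla z|^2,\qquad a_2=\nabla z\cdot\big(\nabla\partial_tz+\tfrac12HA(\nabla z)\big).
\]
Thus $|a_2|\le C|\nabla z|^2+o(1)|\nabla z|$. At the tip of the bowl $a_1=|A|^2H^2>0$, so $a_1\ge c-C|\nabla z|^2$. Hence $-P\ge c\sigma$ for large $\sigma$. The claim is proved.

\emph{Proof of (a).} We have $W_0=-\beta(2-\beta)\xi^2/(16s^2)\le0$ and $\cD_0W_0=(2-\beta)W_0/s$. So $\frac\mu sW_0-\cD_0W_0\le0$. Since $\cE\le Cs^{3/m-3}$, (a) follows from \eqref{claim}.

\emph{Proof of (c).} Put $d=3(s/|\alpha|)^{1/m}-\xi$, which is comparable to $\ell$. If we omit the terms containing $\dot d$ or $\ddot d$, then $W_0=f/(2s)+K^2/4$ and
\[
\cD_0W_0-\frac2sW_0=\frac{K^2}{2s}+\frac{(1-\iI apologize; the display above should read as follows, and the proof continues from it:
\[
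\cD_0W_0-\frac2sW_0=\frac{K^2}{2s}+\frac{(1-\iota)K^3}{2d}\ge\frac{c\,\cE}\ell .
\]
The omitted terms are smaller by a factor $Cs^{1/m}/(\delta\ell^{1-\iota})=o(1)$. Also $0\le W_0\le C_\delta\bar K^2$. For $r_0$ small, independently of $\delta$, and $\mu\le2+c_\delta$, \eqref{claim} gives $\frac\mu sW+P\le-c\bar K^2/s\le-c_\delta s^{-7/3}$.

\emph{Proof of (b).} In this region $\rho=(1+O(s^c))s$, $\omega\le s^c$, $|\nu_\xi|\le s^cJ$ and $|\cT_0''|\le s^cJ^2$, for some $c>0$. In particular $\sigma=O(s^c)$, and \eqref{hess} gives $2(HA-\nabla^2f)\le(1+Cs^c)g/s$. Now $W_0=-\xi^2/(16s^2)$ satisfies $\cD_0W_0=W_0/s$ exactly. By Lemma \ref{geom}, \eqref{lap} and \eqref{Dxi}, each of
\[
\cD W_0-\cD_0W_0,\qquad\cD W_1-W_1/s,\qquad\cD W_2-W_2/s,\qquad\Delta(\Delta f-H^2)
\]
is $O(s^{c-2}(1+\xi^2/s))$. So the same bound holds for $W/s+P$. Since $W\le C/s-\xi^2/(20s^2)$, (b) follows after decreasing $c$.
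\end{proof}

\section{Proof of the main theorem}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{rate}, both flows satisfy $|A|\le C/s$. So all derivatives of their curvatures are bounded by powers of $1/s$. The usual proof that embeddedness is preserved shows that both have tubular neighbourhoods of width $cs$. By \eqref{close} and interpolation, $M^2_t$ is for late $t$ the normal graph over $M_t:=M^1_t$ of a function $u$ which is $O(s^\infty)$ in every $C^l$. The graphical equation \cite[Appendix A]{DH1} then gives
\[
|(\partial_t-\Delta-|A|^2)u|\le O(s^\infty)(|u|+|\nabla u|).
\]
We work on one connected component. If $u$ vanishes identically at some time, we are done by forward and backward uniqueness for smooth flows \cite{Hu}. So assume that it does not.

\emph{Case 1: there is a Type II point of even order $m$.} By Theorem \ref{structure}, for late $t$ the whole component lies in $\{|x|\le Cs^{1/m}\}$. Proposition \ref{weights}(a) and \eqref{f2} give $\lambda\le Cs^{-1-a}$ for some $0<a<1-2/m$. Since $\beta>1$, it follows that
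\[
\|e^{-\xi^2/8s}u\|\ge\|e^{-\beta\xi^2/8s}u\|\ge\exp(-Cs^{-a}).
\]
Choose $\eps>0$ with $1-2/m-2\eps>a$. Multiply $u$ by a cutoff which equals $1$ for $|\xi|\le\frac12s^{1/m+\eps}$ and $0$ for $|\xi|\ge s^{1/m+\eps}$, and use the weight with $\beta=1$. The cutoff changes $v$ and $E$ by $O(\exp(-cs^{-1+2/m+2\eps}))$, so the error is negligible. By Proposition \ref{weights}(b) and \eqref{f2}, $s\lambda$ is bounded above. Hence $\|u\|\ge s^C$, a contradiction.

\emph{Case 2: all Type II points have odd order.} There are finitely many of them, since they are isolated in the compact singular set. If there are none, Theorem \ref{typeI} gives a contradiction at once.

Otherwise, choose disjoint neighbourhoods $\{|x|\le r_0\}$ of these points. In each of them, the slices with $x\ge r_0/2$ are eventually empty, and the flow is smooth up to time $T$ where $x<0$. Let $\varphi$ be a cutoff equal to $1$ for $x\ge-r_0/2$, to $0$ near $x=-r_0$, and to $0$ outside the neighbourhood.

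Where the flow is smooth up to time $T$, the function $u$ satisfies a uniformly parabolic inequality with smooth coefficients, and vanishes to infinite order at $t=T$. By the Escauriaza--Fern\'andez theorem \cite{EF}, such a function is $O(e^{-c/s})$ on compact subsets. Thus, for some $c_1>0$,
\begin{equation}\label{EF}
|u|+|\nabla u|\le e^{-5c_1/s}\qquad\text{on }M_t\cap\operatorname{supp}D\varphi,\text{ for late }t .
\end{equation}

We first claim that
\begin{equation}\label{lower}
\|u\|\ge e^{-o(1)/s}.
\end{equation}
Use the weights of Lemma \ref{cone} at the compact and conical points. Near each Type II point, use $\varphi$ times the weight of Proposition \ref{weights}(c), and put $f=0$ elsewhere. By that proposition and Lemmas \ref{cyl} and \ref{cone}, for small $\delta$ and late $t$,
\[
2(HA-\nabla^2f)\le\frac3{2s}g,\qquad\frac3{2s}W+P\le\frac{C\delta}{s^3},\qquad f\le\frac{C\delta}s,
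\]
with $C$ independent of $\delta$. By \eqref{f2}, eventually $\lambda\le C\delta s^{-2}$, so $\|u\|\ge e^{-C\delta/s}$. Since $\delta$ is arbitrary, \eqref{lower} follows.

Next we claim that, near each Type II point and for late $t$,
\begin{equation}\label{upper}
\|\varphi u\|\le e^{-c_1/s}.
\end{equation}
Let $v=e^{f/2}\varphi u$, with the weight of Proposition \ref{weights}(c) and $\delta$ so small that $0\le f\le c_1/s$. By \eqref{EF}, the error is negligible whenever $\|v\|\ge e^{-3c_1/s}$.

If \eqref{upper} fails, then $\log\|v\|+2c_1/s$ is unbounded above. So at arbitrarily late times it is positive and has nonnegative derivative. At such a time, $\lambda<\frac52c_1s^{-2}$. By \eqref{f2} with $\mu=\frac54$, this bound persists as long as the error is negligible. In turn, it keeps $\|v\|>e^{-3c_1/s}$. So both bounds hold up to time $T$, and \eqref{f2} gives
\[
(s^{5/4}\lambda)'\le-cs^{-13/12}+Cs^{9/4}|\lambda| .
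\]
Hence $\lambda$ becomes negative. Now \eqref{f2} with $\mu=2+c_\delta$ gives $\lambda\le-cs^{-2-c_\delta/2}$ for late $t$. This contradicts $\lambda\ge-\sup W\ge-Cs^{-2}$, and proves \eqref{upper}.

Finally, let $u_0=(1-\sum\varphi)u$, with the sum taken over the Type II points. By \eqref{lower} and \eqref{upper}, $\|u_0\|\ge e^{-o(1)/s}$. So, by \eqref{EF}, $u_0$ satisfies the hypotheses of Theorem \ref{typeI}. Thus $\|u\|\ge\|u_0\|\ge s^C$, a contradiction.
\end{proof}

\appendix
\section{The flow in terms of its slices}

A hypersurface with strictly convex slices is parametrised by $X(x,\theta)=(x,h\theta+\nabla h)$, where $\nabla$ is now the derivative on $S^k$. Its normal is $(-h_x,\theta)/\sqrt{1+h_x^2}$. Put $B=\nabla^2h+hg_{S^k}$. For vectors $e,e'$ tangent to the slice,
\begin{equation}\label{sff}
A(e,e')=\frac{B^{-1}(e,e')}{\sqrt{1+h_x^2}},\qquad A(X_x,e)=0,\qquad A(X_x,X_x)=\frac{-h_{xx}}{\sqrt{1+h_x^2}} .
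\end{equation}
The tangent vector $X_x-(0,\nabla h_x)=(1,h_x\theta)$ is orthogonal to the slice. So MCF becomes
\begin{equation}\label{heq}
h_t=-\tr B^{-1}+\frac{h_{xx}-B^{-1}(\nabla h_x,\nabla h_x)}{1+h_x^2}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{ode}]
Scale so that $\sigma=1$. Substitute \eqref{h} into \eqref{heq}, and project onto the harmonics of degree $0$, $1$, and at least $2$. For $p_t$, use $p_t=\partial_x\gamma_t$. This expresses $\cT_t,\gamma_t,p_t,q_t$ as convergent power series in $V$ and $\partial_x^iV$, $i\le3$.

Tilted shrinking cylinders are solutions. So every term of these series contains either $q$ or some $\partial_x^iV$ with $i\ge1$, and every term of $p_t$ contains a factor of the second kind. Since $[\,\cdot\,]$ is submultiplicative, the first two estimates follow.

Linearising in $q$ gives
\[
q_t=\Big(1+\frac1{2k}\Delta_{S^k}\Big)q+\mathcal R .
\]
The remainder $\mathcal R$ involves at most two derivatives in $\theta$. Moser's product estimate on $S^k$, and Young's inequality for the Taylor coefficients, give
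\[
[\mathcal R]_{2,H^{l-1}}\le C\eps_*[q]_{2,H^{l+1}}+CI .
\]
The operator $1+\Delta_{S^k}/2k$ is at most $-1/k$ on harmonics of degree at least two. So its quadratic form in $H^l$ is at most $-c\|\cdot\|_{H^{l+1}}^2$. The $H^l$ energy estimate, summed against the nonincreasing weights $w_j^2$, gives the last inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hol}]
Normalise so that $\sigma=1$, $t_0=0$ and $x_1=0$. Given $\eps'>0$, take $\Lambda$ large and then $\eps$ small. Pseudolocality, comparison with spheres, and uniqueness of the cylindrical flow give the following. On $|x|\le L-\Lambda/4$ and for $0\le t\le\frac34$, the slices remain convex. Moreover, on unit intervals and modulo translations of $\R^n$, $h$ is $\eps'$-close to $\sqrt{2k(1-t)}$ in the parabolic H\"older space $C^{2,1/2}$.

Choose $\chi_1$ smooth, with $|\chi_1'|\le1$ and bounded higher derivatives, such that
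\[
(L-|x|-\Lambda)_+\le\chi_1\le(L-|x|-\Lambda/2)_+ .
\]
For real $\lambda\in(-1,1)$, the function $h_\lambda(x,\theta,t)=h(x+\lambda\eta\chi_1(x),\theta,t)$ solves \eqref{heq} with $\partial_x$ replaced by $(1+\lambda\eta\chi_1')^{-1}\partial_x$. It equals $h$ near the ends of the interval $|x|\le L-\Lambda/4$. By hypothesis, the initial values of this Dirichlet problem make sense for all complex $|\lambda|<1$, and depend holomorphically on $\lambda$. The compatibility conditions do not depend on $\lambda$.

Take as unknown
\[
h_\lambda(t)-h_\lambda(0)-\big(h(t)-h(0)\big).
\]
It has zero initial and boundary values. Its equation involves $h_\lambda(0)$ only through $B$ and $x$-derivatives, which do not see translations. For small $\eps',\eta$, and then small $\eps$, this equation is a small perturbation of the linearisation of \eqref{heq} at the shrinking cylinder, with a small forcing term.

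Schauder estimates and the contraction principle give a unique small complex-valued solution in $C^{2,1/2}$, with constants independent of $L$. As a uniform limit of iterates, it is holomorphic in $\lambda$. By uniqueness, for real $\lambda$ it is given by the formula above. So $h(\cdot,\theta,t)$ extends holomorphically to each disc of radius $\eta\chi_1(x)$ about $x$. These extensions agree on the real axis, and the discs cover $\Omega(0,L-\Lambda)$. For $t\ge\frac14$, interior estimates in $\theta$ and interpolation give $|V|\le\eps_*$, if $\eps'$ and $\eps$ are small enough. The choices of $\eps'$ and $\Lambda$ did not depend on $\eta$.
\end{proof}

\end{document}
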